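# First passage of integrated Lévy processes by conformal welding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the first passage problem for the integral of an arbitrary real Lévy process. Wiener–Hopf theory writes $q+\Psi$, where $\Psi$ is the characteristic exponent, as a product of two analytic functions. We write its primitive as a *composition* of two conformal maps, and show that the inner map gives the joint law of the passage time and the impact speed. This yields a Spitzer formula and a necessary and sufficient condition for regular variation of the survival probability. We deduce the conjectured universality of the persistence exponent $\rho/(1+\alpha(1-\rho))$, for Lévy processes and for random walks. We also settle two questions of Aurzada and Simon on regularity and oscillation.

## 1. Introduction

### 1.1 The problem and previous results

Let $L$ be a real Lévy process with Lévy measure $\Pi$ and $Ee^{i\xi L_t}=e^{-t\Psi(\xi)}$. Consider the Langevin equation
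$$\ddot x=-\gamma\dot x+\dot L,\qquad \gamma\ge0. \tag{1.1}$$
For stable noise, Hintze and Pavlyukevich [HP] proved that when friction dominates, the rescaled passage times of $x$ converge to those of $L$. Inertia disappears in that limit, and Wiener–Hopf theory applies. We develop the corresponding theory for the purely inertial case $\gamma=0$, that is, for
$$Y_t=\int_0^tL_s\,ds .$$
The best previous results we know are the following.

* **Brownian motion.** The joint law of passage time and impact speed is due to McKean [McK], with extensions by Goldman [Go] and Lachal [La].
* **Strictly stable processes.** Let $\alpha$ be the index and $\rho=P(L_1>0)\in(0,1)$. Profeta and Simon [PS] computed the law of the impact speed for starting points on the axes. They proved that the survival probability is $t^{-\theta(\alpha,\rho)+o(1)}$, where
$$\theta(\alpha,\rho)=\frac{\rho}{1+\alpha(1-\rho)}.$$
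Their arXiv version states bounds up to constant factors.
* **Light tails.** The exponent $1/4$ holds for centred Lévy processes with exponential moments [AD] and for centred random walks with finite variance [Si, DDG]. Exact asymptotics are known for walks with $2+\delta$ moments [DW].
* **Heavy tails.** For walks, the exponent was known for classes with a spectrally one-sided limit [DDG, Vy]. The theory in [BBT] requires that the velocity cannot jump across zero.

Universality of $\theta(\alpha,\rho)$ over the domain of attraction is stated as an open conjecture in [BBT, §1.2]. Aurzada and Simon [AS, §3.2] note that there is no basic fluctuation theory for integrated Lévy processes. They ask when $Y$ becomes positive immediately, and whether $Y$ passes every level when $L$ oscillates.

### 1.2 Notation

Let $D=\{(x,v):x>0\}\cup\{(0,v):v>0\}$. For $z=(x,v)\in D$ put
$$X_t=x+vt-Y_t,\qquad V_t=v-L_t,\qquad T=\inf\{t>0:X_t=0\},\qquad W=-V_T .$$
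Thus $X$ is the distance to the barrier and $W$ is the impact speed. We write $P_z$ to indicate the starting point, and $P_v$ for $P_{(0,v)}$. Expressions containing $e^{-qT}$ vanish on $\{T=\infty\}$. Let $e_q$ be an independent exponential time of rate $q>0$.

Define the running mean and its maximum by
$$R_t=Y_t/t,\quad R_0=0,\qquad \hat R_t=L_t-R_t,\qquad M_t=\max_{s\le t}R_s .$$
Then $P_v(T>t)=P(M_t<v)$. The role played by $\{L_t>0\}$ in the classical theory will be played by the event that $Y$ lies below its chord:
$$A_t=\{Y_s<sY_t/t\ \text{ for all }0<s<t\},\qquad \theta_t=P(A_t).$$

Finally, put
$$\Phi(\xi)=q\xi+\int_0^\xi\Psi(s)\,ds,\qquad\xi\in\mathbb R .$$
Since $\operatorname{Re}\Phi'\ge q$, the curve $\Phi(\mathbb R)$ is a $C^1$ graph over the real axis, passing through $0$. Let $\Omega$ be the open region below it. A **welding** of $\Phi$ is a pair $(f,g)$ such that:

* $f$ maps the upper half-plane $\mathbb H$ conformally onto one side of a Jordan curve through $\infty$;
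* $g$ maps the other side conformally onto $\Omega$;
* both maps fix $\infty$, and their boundary values satisfy $\Phi=g\circ f$ on $\mathbb R$.

### 1.3 Results

**Theorem 1 (exact solution).** *For every Lévy process and every $q>0$, the function $\Phi$ has a welding. The map $f$ is unique up to composition with a complex affine map. It can be normalised by $f(0)=0$, $f'(0)=1$, and then*
$$Ee^{i\xi M_{e_q}}=\frac{\xi}{f(\xi)},\qquad \operatorname{Im}\xi\ge0. \tag{1.2}$$
*Put $F(a)=-if(ia)$. For distinct $a,b>0$,*
$$\int_0^\infty e^{-av}E_v\big[e^{-qT-bW}\big]\,dv=\frac1{a-b}-\frac{F'(b)}{F(a)-F(b)}, \tag{1.3}$$
$$\frac{F(a)-F(b)}{a-b}=\exp\int_0^\infty e^{-qt}E\big[1-e^{-aR_t-b\hat R_t};A_t\big]\frac{dt}t. \tag{1.4}$$
*In particular, $M_{e_q}$ is infinitely divisible and*
$$Ee^{-aM_{e_q}}=\exp\Big(-\int_0^\infty e^{-qt}E\big[1-e^{-aR_t};A_t\big]\frac{dt}t\Big). \tag{1.5}$$

Formula (4.1) below extends (1.3) to all starting points. Next define
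$$\kappa(q)=\exp\int_0^\infty(e^{-t}-e^{-qt})\,\theta_t\,\frac{dt}t .$$

**Theorem 2 (survival probabilities).** *For every Lévy process and every $z=(x,v)\in D$, the limit*
$$h(z)=\lim_{q\downarrow0}P_z(T>e_q)/\kappa(q)$$
*exists and is finite. It is positive if $v>0$, or if $P(L_t<v)>0$ for all $t>0$.*

*Let $\theta\in[0,1)$ and $h(z)>0$. Then $P_z(T>t)$ is regularly varying with index $-\theta$ if and only if $t^{-1}\int_0^t\theta_s\,ds\to\theta$. In that case*
$$P_z(T>t)\sim \frac{h(z)\,\kappa(1/t)}{\Gamma(1-\theta)},\qquad t\to\infty. \tag{1.6}$$

The positivity condition covers a start at rest ($v=0$) whenever $L$ is not a subordinator.

**Theorem 3 (universality).** *Let $L^*$ be strictly $\alpha$-stable, $\alpha\in(0,2]$, with $\rho=P(L_1^*>0)\in(0,1)$. Put $\theta=\theta(\alpha,\rho)$.*

1. *If $L_t/b_t\Rightarrow L_1^*$ as $t\to\infty$ for some $b_t>0$, then $\theta_t\to\theta$. Hence (1.6) holds whenever $h(z)>0$, and the survival probability is regularly varying with index $-\theta$.*
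2. *If $L=L^*$, then $P_z(T>t)\sim h(z)t^{-\theta}/\Gamma(1-\theta)$, with $0<h(z)<\infty$ for every $z\in D$.*
3. *Let $S$ be a random walk with $S_n/b_n\Rightarrow L_1^*$, and put $I_n=S_1+\dots+S_n$. For every $x\ge0$, the sequence $P(I_1\le x,\dots,I_n\le x)$ is regularly varying with index $-\theta$.*

The last result holds for every value of the friction.

**Theorem 4 (regularity and oscillation).** *Let $L$ be any Lévy process, let $\gamma\ge0$, and let $x$ solve (1.1) with $x_0=\dot x_0=0$.*

1. *The process $x$ enters $(0,\infty)$ immediately a.s. if and only if $L$ does. This happens if and only if $\int_0^1\theta_t\,dt/t=\infty$.*
2. *We have $\sup x=\infty$ a.s. if and only if $\sup L=\infty$ a.s. This happens if and only if $\int_1^\infty\theta_t\,dt/t=\infty$.*

### 1.4 Two illustrations

These are not used in the proofs.

For standard Brownian motion, $\Phi(\xi)=q\xi+\xi^3/6$. The substitution $\xi=2\sqrt{2q}\sinh u$ turns $\Phi$ into a multiple of $\sinh 3u$, and the welding is elementary:
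$$F(a)=\tfrac43\sqrt{2q}\,\big(1+\sin\tfrac{3\phi}2-\cos\tfrac{3\phi}2\big),\qquad a=2\sqrt{2q}\sin\phi .$$
Letting $q\downarrow0$ recovers the classical asymptotics $P_v(T>t)\sim3\Gamma(\frac14)2^{-3/4}\pi^{-3/2}v^{1/2}t^{-1/4}$.

For a stable process and, formally, $q=0$, the region $\Omega$ is a sector of angle $\pi(1+\alpha-2\alpha\rho)$. It is glued to $\mathbb H$ by a map homogeneous of degree $1+\alpha$. The two angles add up to $2\pi$ exactly when $f$ has degree $(1+\alpha)/(1+\alpha-\alpha\rho)=1+\alpha\theta(\alpha,\rho)$. This explains the form of the Profeta–Simon exponent.

## 2. Preliminaries

Constants $c,C$ may change from line to line. We often use that $T$ is pathwise nondecreasing in $x$ and in $v$.

**Impact speed.** The time $T$ is announced by the passage times for smaller $x$, or for smaller $v$ when $x=0$. By quasi-left-continuity, $L$ does not jump at $T$. Hence $W\ge0$, and $E_z[e^{-qT-bW}]$ is left-continuous in $x$, and in $v$ when $x=0$.

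**Generic levels.** Fix $v$. The function $Y_t-vt$ is locally Lipschitz, with derivative $L_t-v$ outside a countable set. By the area formula and Fubini's theorem, almost every level has the following property a.s.: it is visited finitely often in bounded time, and at each visit $L$ is continuous and $L_t\ne v$. We call such levels, and the corresponding levels of $X$, *generic*. Their visits are alternately upcrossings and downcrossings.

**The running mean.** Since $R_t=\int_0^t(1-u/t)\,dL_u$, its characteristic function is $\exp(-t\int_0^1\Psi(s\xi)\,ds)$. So the laws of $R_t$ form a convolution semigroup. The Kolmogorov–Rogozin concentration inequality gives, for $a>0$,
$$E[e^{-aR_t};R_t>0]=O(t^{-1/2}),\qquad t\to\infty. \tag{2.1}$$
This is also true, trivially, when $R_t$ is deterministic.

**Lemma 1.** *On $A_t$ we have $R_t>0$ and $\hat R_t>0$ a.s. The measure*
$$\Lambda(dv,dw)=\int_0^\infty e^{-qt}P(R_t\in dv,\hat R_t\in dw,A_t)\frac{dt}t$$
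*is symmetric and integrates $1\wedge(v+w)$. Moreover,*
$$dv\,E_v[e^{-qT};W\in dw]=w\,\Lambda(dv,dw). \tag{2.2}$$

*Proof.* The reversed process $\tilde L_s=L_t-L_{(t-s)-}$ has the law of $L$ on $[0,t]$. It satisfies
$$\tilde R_t=\hat R_t,\qquad s\tilde R_t-\tilde Y_s=(t-s)R_t-Y_{t-s}.$$
So reversal preserves $A_t$ and exchanges $R_t$ and $\hat R_t$. This proves symmetry.

On $A_t$ we have $R_t\ge0$, by letting $s\downarrow0$. If $L$ has a Gaussian part, $R_t$ has no atoms. Also $R_t\neq0$ a.s. on the event that $L$ jumps in $(0,t)$, because the jumps exceeding any $\varepsilon$ in modulus occur at independent uniform times. In the remaining case $L$ is linear on $[0,t]$, and $A_t$ forces a positive slope. Thus $R_t>0$ a.s. on $A_t$, and by symmetry $\hat R_t>0$.

Integrability follows from $R_t+\hat R_t=L_t$ and $E[1\wedge|L_t|]=O(\sqrt t)$.

The path $R$ is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$, with $R_t'=\hat R_t/t$ a.e. It maps its set of strict record times
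$$\mathcal R=\{t>0:R_s<R_t\text{ for all }0\le s<t\}$$
bijectively onto $\{v>0:T(v)<\infty\}$. The inverse is $v\mapsto T(v)$, the passage time from $(0,v)$. For measurable $\psi\ge0$, the area formula gives
$$\int_{\{T(v)<\infty\}}\psi\big(T(v),v,L_{T(v)}-v\big)\,dv=\int_{\mathcal R}\psi(t,R_t,\hat R_t)\,\hat R_t\,\frac{dt}t .$$
For each $t$, the event $\{t\in\mathcal R\}$ equals $A_t$ a.s. Taking expectations proves (2.2). ∎

In particular,
$$\theta_t\le P(L_t>0). \tag{2.3}$$
We also need another description of $A_t$. For $0<s<t$ put
$$B_t(s)=\frac{Y_t-Y_s}{t-s}-\frac{Y_s}s=\int_0^t\min\Big(\frac us,\frac{t-u}{t-s}\Big)\,dL_u. \tag{2.4}$$
Its limits at $s=0$ and $s=t$ are a.s. $R_t$ and $\hat R_t$. By Lemma 1, $A_t=\{\inf_sB_t(s)>0\}$ a.s. The kernel in (2.4) lies between $\min(u,t-u)/t$ and $1$.

## 3. Proof of Theorem 1

Fix $q,b>0$ and define
$$u(v)=E_v[e^{-qT-bW}]\quad(v>0),\qquad u(v)=e^{bv}\quad(v\le0).$$
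We show that the reciprocal of the Fourier transform of $u$ is the welding map.

### Step 1. The Fourier transform

We have $0\le u\le1$. By Lemma 1,
$$\int_0^\infty vu(v)\,dv=\int vwe^{-bw}\,d\Lambda=\int vwe^{-bv}\,d\Lambda\le\int_0^\infty ve^{-bv}\,dv .$$
So $(1+|v|)u(v)$ is integrable. Put
$$H(\xi)=\int_{\mathbb R}e^{i\xi v}u(v)\,dv=\frac1{b+i\xi}+\int_0^\infty e^{i\xi v}u(v)\,dv .$$
The last expression extends $H$ meromorphically to $\mathbb H$, with a single simple pole at $ib$. The extension is $C^1$ up to $\mathbb R$ and tends to $0$ at infinity in $\overline{\mathbb H}$. On $\mathbb R$ the derivative $H'$ is bounded, and the same use of symmetry gives
$$H'(\xi)=i\int_0^\infty ve^{-bv}\Big(E_v\big[e^{-qT}e^{-i\xi V_T}\big]-e^{-i\xi v}\Big)\,dv. \tag{3.1}$$

### Step 2. Vanishing moments

**Lemma 2.** *For every integer $n\ge8$,*
$$\int_{\mathbb R}H(\xi)\,(\Phi(\xi)-i)^{-n-1}\,\Phi'(\xi)\,d\xi=0 .$$

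*Proof.* Let $y(\xi)=1+i\Phi(\xi)$. We have $y(0)=1$ and $|\operatorname{Im}y(\xi)|\ge q|\xi|$, so $y$ avoids $(-\infty,0]$. We claim that
$$|y(\xi)|\ge c(1+|\xi|),\qquad \operatorname{Re}\sqrt{y(\xi)}\ge c>0. \tag{3.2}$$
The first bound is clear. For the second, integrate the Lévy–Khintchine formula, with linear coefficient $\mu_0$ and Gaussian variance $\sigma^2$:
$$\frac{\operatorname{Re}\Phi(\xi)}\xi=q+\frac{\sigma^2\xi^2}6+\int\Big(1-\frac{\sin\xi j}{\xi j}\Big)\Pi(dj),$$
$$\frac{\operatorname{Im}\Phi(\xi)}\xi=-\frac{\mu_0\xi}2+\int\Big(\frac{\xi j}2 1_{|j|\le1}-\frac{1-\cos\xi j}{\xi j}\Big)\Pi(dj).$$
For real $s$ we have $|s/2-(1-\cos s)/s|\le C|s|(1-s^{-1}\sin s)$. Hence, for $|\xi|\ge1$,
$$|\operatorname{Im}\Phi|\le C|\xi|\,|\operatorname{Re}\Phi|\le C(\operatorname{Re}\Phi)^2 .$$
Thus $|y|\le C(\operatorname{Im}y)^2$, and so $\operatorname{Re}\sqrt y\ge|\operatorname{Im}y|/(2\sqrt{|y|})\ge c$. Compactness handles $|\xi|\le1$. This proves (3.2).

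Let $K_n$ be the modified Bessel function. For $x>0$ and $y\notin(-\infty,0]$ put
$$G_n(x,y)=2(x/y)^{n/2}K_n(2\sqrt{xy}).$$
For $y>0$ this equals $\int_0^\infty p^{n-1}e^{-py-x/p}\,dp$. By analytic continuation,
$$\partial_xG_n=-G_{n-1},\qquad\partial_yG_n=-G_{n+1}.$$
For $n\ge1$, $G_n$ extends continuously to $x=0$ with $G_n(0,y)=(n-1)!\,y^{-n}$. The standard asymptotics of $K_n$ at $0$ and $\infty$ give $|s^nK_n(s)|\le C_n(1+|s|)^ne^{-\operatorname{Re}s}$ for $\operatorname{Re}s>0$. With (3.2), this yields
$$|G_n(x,y(\xi))|\le C|y(\xi)|^{-n/2}(1+\sqrt x)^ne^{-2c\sqrt x}\le C(1+|\xi|)^{-n/2}, \tag{3.3}$$
uniformly in $x\ge0$.

For $n\ge8$ define
$$\varphi(x,v)=\int_{\mathbb R}e^{-i\xi v}G_n(x,y(\xi))\,d\xi .$$
By (3.3), the functions $\varphi,\varphi_x,\varphi_v,\varphi_{vv}$ are bounded and continuous on $[0,\infty)\times\mathbb R$. The generator $\mathcal L$ of $V$ multiplies $e^{-i\xi v}$ by $-\Psi(\xi)$, and $|\Psi(\xi)|\le C(1+\xi^2)$. Integrate by parts, using $\partial_y\partial_xG_n=G_n$ and $-iy'=q+\Psi$:
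$$v\varphi_x=\int e^{-i\xi v}(q+\Psi(\xi))G_n(x,y(\xi))\,d\xi=q\varphi-\mathcal L\varphi .$$
By Itô's formula, $e^{-qt}\varphi(X_t,V_t)$ stopped at $T$ is a bounded martingale. Hence
$$\varphi(0,v)=E_v[e^{-qT}\varphi(0,V_T)],\qquad v>0.$$
Integrate this against $ve^{-bv}\,dv$ and use (3.1). We obtain $\int H'(\xi)y(\xi)^{-n}\,d\xi=0$. Since $y=i(\Phi-i)$, one more integration by parts proves the lemma. ∎

### Step 3. Continuation to the other side

**Lemma 3.** *There is a function $J$, continuous on $\overline\Omega\cup\{\infty\}$ and holomorphic in $\Omega$, with $J(\infty)=0$ and $J\circ\Phi=H$ on $\mathbb R$.*

*Proof.* Let $r$ be the inverse function of $\operatorname{Re}\Phi$, so that $0<r'\le1/q$. Note that $i\notin\overline\Omega$. On $\overline\Omega$ put
$$\mathcal E(\zeta)=H(r(\operatorname{Re}\zeta))\,(\zeta-i)^{-9}.$$
This function is bounded and $C^1$, and $\bar\partial\mathcal E$ is bounded and integrable. Therefore the area integral
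$$\mathcal K(\omega)=\frac1\pi\iint_\Omega\frac{\bar\partial\mathcal E(\zeta)}{\zeta-\omega}\,d^2\zeta$$
is bounded and continuous on $\mathbb C$. The Cauchy–Pompeiu formula applies, by a cutoff at infinity, and gives
$$1_\Omega(\omega)\mathcal E(\omega)+\mathcal K(\omega)=\frac1{2\pi i}\int_{\partial\Omega}\frac{\mathcal E(\zeta)}{\zeta-\omega}\,d\zeta,\qquad\omega\notin\partial\Omega .$$
By Lemma 2, all Taylor coefficients of the right side at $\omega=i$ vanish. So $\mathcal K=0$ above $\partial\Omega$, and by continuity on $\partial\Omega$.

It follows that $J=(\zeta-i)^9(\mathcal E+\mathcal K)$ is holomorphic in $\Omega$ and continuous on $\overline\Omega$. It has polynomial growth and satisfies $J\circ\Phi=H$.

On $\overline\Omega$ the number $1+i\zeta$ avoids $(-\infty,0]$. So $J(\zeta)\exp(-\varepsilon(1+i\zeta)^{1/4})$ tends to $0$ at infinity for each $\varepsilon>0$. The maximum principle, followed by $\varepsilon\downarrow0$, gives $|J|\le\sup_{\mathbb R}|H|$.

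Finally, $\Omega$ is a Jordan domain on the Riemann sphere. Transferred to the disc by Carathéodory's theorem, the bounded function $J$ is the Poisson integral of its boundary values. These are continuous once we set $J(\infty)=0$. Hence $J$ is continuous at $\infty$. ∎

### Step 4. The welding

Put $\tilde\Phi(s+it)=\Phi(s)+it$ for $t\le0$. This is an orientation-preserving $C^1$ diffeomorphism of the closed lower half-plane onto $\overline\Omega$. Define a continuous self-map of the sphere by
$$\Theta=H\ \text{ on }\overline{\mathbb H},\qquad\Theta=J\circ\tilde\Phi\ \text{ on the lower half-plane},\qquad\Theta(\infty)=0 .$$
We show that $\Theta$ is a homeomorphism.

The compact set $N=H(\mathbb R)\cup\{0\}$ has zero area, because $H$ is $C^1$. For $c\in\mathbb C\setminus N$, apply the argument principle to $H-c$ in $\mathbb H$ and to $J-c$ in $\Omega$. The two boundary images are the same closed curve with opposite orientations, so the winding numbers cancel. There is exactly one pole. Hence **$c$ has exactly one preimage under $\Theta$.**

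Consequently, $\Theta$ is injective on any open subset of $\mathbb C$ on which it is an open map. Otherwise an open set of values would have two preimages. Now $H$ and $J$ are nonconstant, since $u\ne0$ and both vanish at infinity. So both are univalent.

Being bounded and univalent, $J$ has finite Dirichlet integral. Thus $\Theta$ is continuous across $\mathbb R$ and has locally square-integrable derivatives up to $\mathbb R$ on both sides. It is therefore in $W^{1,2}_{\rm loc}$ near $\mathbb R$. It solves the Beltrami equation $\bar\partial\Theta=\mu\,\partial\Theta$, where
$$\mu=0\ \text{ in }\mathbb H,\qquad\mu(s+it)=\frac{\Phi'(s)-1}{\Phi'(s)+1}\quad(t<0).$$
Since $\operatorname{Re}\Phi'\ge q$, the coefficient $|\mu|$ is locally bounded away from $1$.

We use two local consequences of Stoïlow factorisation for such an equation [AIM, §5.5]. Nonconstant continuous $W^{1,2}_{\rm loc}$ solutions are open. Two homeomorphic solutions differ by a conformal map.

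By the first, $\Theta$ is open on $\mathbb C$, and hence injective there. It omits $0$ on $\mathbb C$. Indeed, a bounded neighbourhood of a zero would cover all small values, and some of these are also taken near infinity. So $\Theta$ is a continuous injection of the sphere into itself, and thus a homeomorphism.

Now $\chi=1/\Theta$ is a homeomorphism of $\mathbb C$. The maps $f=\chi|_{\overline{\mathbb H}}=1/H$ and $g=\tilde\Phi\circ\chi^{-1}=(1/J)^{-1}$ form a welding.

Let $(f_1,g_1)$ be any other welding. Glue $f_1$ on $\overline{\mathbb H}$ to $g_1^{-1}\circ\tilde\Phi$ on the lower half-plane. The result is a homeomorphism of $\mathbb C$. By the same area argument, it is a $W^{1,2}_{\rm loc}$ solution of the same Beltrami equation. It therefore differs from $\chi$ by a conformal automorphism of $\mathbb C$, which is affine. This proves uniqueness.

### Step 5. The formulas

Fix a welding with $f(0)=0$, and put $F(a)=-if(ia)$. The welding problem does not involve $b$. So for every $b>0$, the function $1/H(ia)$ is an affine function of $F(a)$.

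Let $k(a,b)$ be the left side of (1.3). Then $H(ia)=(b-a)^{-1}+k(a,b)$, so $1/H(ia)$ vanishes at $a=b$ with derivative $-1$. Hence
$$\frac1{H(ia)}=\frac{F(b)-F(a)}{F'(b)},$$
which is (1.3).

Put $\ell(a,b)=\int(1-e^{-av-bw})\,d\Lambda$. By (2.2), $\partial_b\ell=k$. Formula (1.3) therefore says that the nonvanishing function
$$\frac{F(a)-F(b)}{a-b}\,e^{-\ell(a,b)}$$
does not depend on $b$. It is symmetric, so it is constant. Multiply $f$ by a constant to make it equal to $1$. This gives (1.4).

Letting $b\downarrow0$ in (1.4) gives $F(a)=ae^{\ell(a,0)}$. Also $F'(b)=e^{\ell(b,b)}\to1$. Letting $b\downarrow0$ in (1.3) now gives
$$\int_0^\infty e^{-av}P(M_{e_q}\ge v)\,dv=\frac1a-\frac1{F(a)} .$$
Thus $Ee^{-aM_{e_q}}=a/F(a)=e^{-\ell(a,0)}$, which is (1.5). Analytic continuation gives (1.2), and with it $f'(0)=1$. ∎

## 4. Arbitrary starting points

### 4.1 The exact law

A crossing argument, classical in the Brownian case [Go, La], reduces every starting point to the function $u$ determined by (1.3). Let $v\in\mathbb R$, and let $\psi\ge0$ be bounded, measurable and zero on $(-\infty,0]$. Then
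$$\int_0^\infty\psi(x)E_{(x,v)}[e^{-qT-bW}]\,dx=\int_0^\infty e^{-qt}E\big[\psi(Y_t-vt)\,(L_t-v)\,u(v-L_t)\big]\,dt. \tag{4.1}$$

To prove this, take a generic $x>0$. Let $T=T_1<T_2<\cdots$ be the zeros of $X$, and put $a_j=E_{(x,v)}[e^{-qT_j}u(V_{T_j})]$. The strong Markov property gives $a_{2j}=a_{2j+1}$. Hence
$$\sum_{j\text{ odd}}a_j=a_1+\sum_{j\text{ even}}a_j .$$
Integrate against $\psi(x)\,dx$. By the area formula, the odd and even sums become the positive and negative parts of the right side of (4.1). The positive part is finite because $we^{-bw}\le1/b$. Subtracting proves (4.1).

By the left-continuity noted in §2, formulas (1.3) and (4.1) determine the law of $(T,W)$ for every $z\in D$.

### 4.2 Proof of Theorem 2

**Boundary points.** Put $U_q(v)=P_v(T>e_q)/\kappa(q)$. This is positive, because $M_t\to0$ as $t\downarrow0$.

Let $q<q'$. By (1.5), $M_{e_q}$ has the law of $M_{e_{q'}}$ plus an independent nonnegative compound Poisson variable. That variable vanishes with probability $\kappa(q)/\kappa(q')$. Hence $U_q(v)$ increases as $q\downarrow0$. Also by (1.5),
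$$\int_0^\infty e^{-av}U_q(v)\,dv=\frac1a\exp\int_0^\infty\big(e^{-qt}E[e^{-aR_t};A_t]-e^{-t}\theta_t\big)\frac{dt}t .$$
By (2.1), this stays bounded as $q\downarrow0$. Since $U_q$ is nondecreasing in $v$, we get $U_q(v)\uparrow h(0,v)\in(0,\infty)$ for every $v>0$.

**Existence of the limit for $x>0$.** If $\theta_t\equiv0$, then $\kappa\equiv1$ and the limit is $P_z(T=\infty)$. Assume otherwise. Choose a generic level $y>x$ for $X$, with upcrossing times $\sigma_1<\sigma_2<\cdots$. Decomposing at the last upcrossing before $e_q$ gives
$$\frac{P_z(T>e_q)}{\kappa(q)}=\frac q{\kappa(q)}E_z\int_0^Te^{-qt}1_{X_t\le y}\,dt+\sum_jE_z\big[e^{-q\sigma_j}U_q(V_{\sigma_j});\sigma_j<T\big]. \tag{4.2}$$
The sum increases as $q\downarrow0$. The factor
$$\frac q{\kappa(q)}=\exp\int_0^\infty(e^{-t}-e^{-qt})(1-\theta_t)\frac{dt}t$$
decreases to a finite limit. So (4.2) has a limit in $[0,\infty]$, provided that
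$$E_z\int_0^T1_{X_t\le y}\,dt<\infty. \tag{4.3}$$

To prove (4.3), note that $P(R_t>0)>0$ for some $t$. By the convolution property, there is $t_0\ge1$ with $c_0=P(R_{t_0}>1+y)>0$. From any state in $Q=\{X\le y,V\le1\}$, the process is absorbed within time $t_0$ with probability at least $c_0$.

Let $\eta_1$ be the first entrance time to $Q$, and let $\eta_{j+1}$ be the first entrance at or after $\eta_j+t_0$. The number $\mathcal N$ of indices with $\eta_j<T$ has a geometric tail. On each of the intervals $[0,\eta_1)$ and $[\eta_j+t_0,\eta_{j+1})$, the derivative of $X\wedge y$ is a.e. at least $1_{X<y}$. Each such interval therefore contributes at most $y$ to the integral in (4.3). That integral is at most $(y+t_0)(1+\mathcal N)$, which proves (4.3).

**Finiteness.** For large $v_0$, the event $\{T>1,X_1\ge x,V_1\ge v\}$ has $P_{v_0}$-probability $c>0$. By monotonicity, $P_{v_0}(T>e_q)\ge ce^{-q}P_z(T>e_q)$. Hence $h(z)<\infty$.

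**Positivity.** If $v>0$, then $h(x,v)\ge h(0,v)>0$. Suppose instead that $x>0$ and $P(L_t<v)>0$ for all $t$. Apply Harris's inequality to the increments of $L$ on a grid and pass to the limit. For small $t$ this gives
$$P_z(T>t,V_t>0)\ge P_z(T>t)\,P(L_t<v)>0 .$$
The Markov property and Fatou's lemma then give $h(z)>0$.

**Regular variation.** We have $(\log\kappa)'(q)=\int_0^\infty e^{-qt}\theta_t\,dt$, which is monotone in $q$. So $\kappa$ is regularly varying at $0$ with index $\theta$ if and only if $q\int_0^\infty e^{-qt}\theta_t\,dt\to\theta$. By Karamata's Tauberian theorem, this is equivalent to $t^{-1}\int_0^t\theta_s\,ds\to\theta$. Finally,
$$q\int_0^\infty e^{-qt}P_z(T>t)\,dt\sim h(z)\kappa(q).$$
Karamata's theorem and the monotone density theorem [BGT, §1.7] give the stated equivalence and (1.6). ∎

## 5. Proof of Theorem 3

### 5.1 Lévy processes

For $L=L^*$, scaling shows that $\theta_t$ is a constant $\theta^*$. By (2.3), $\theta^*\le\rho<1$. Thus $\kappa(q)=q^{\theta^*}$. Each $L_t^*$ has support $\mathbb R$, so Theorem 2 gives
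$$P_z(T>t)\sim h(z)t^{-\theta^*}/\Gamma(1-\theta^*),\qquad0<h(z)<\infty .$$
By [PS, Theorem A], this probability is $t^{-\theta(\alpha,\rho)+o(1)}$. Hence $\theta^*=\theta$, which proves part 2.

Now suppose that $L_t/b_t\Rightarrow L^*_1$. Then $(L_{st}/b_t)_{s\le1}\Rightarrow L^*$ in the Skorokhod $J_1$ topology.

The functional $\inf_{0<s<1}B_1(s)$ of (2.4) is continuous in this topology. Indeed, away from $s=0$ and $s=1$ it suffices that the integrated paths converge uniformly. Near the endpoints, the averages over $[0,s]$ and $[s,1]$ are uniformly close to the one-sided limits of the limiting path.

For $L^*$, this functional has no atom at $0$. If $\alpha<2$, then by (2.4) it is strictly increasing in the size of any given jump. The size of the first jump exceeding $\varepsilon$ in modulus has a diffuse law, given everything else. Letting $\varepsilon\downarrow0$ proves the claim. If $\alpha=2$, write $L^*_s$ as a bridge plus the independent term $sL_1^*$. That term adds $L^*_1/2$ to $B_1$.

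Consequently $\theta_t\to\theta^*=\theta$. Part 1 follows from Theorem 2.

### 5.2 Random walks

In this subsection $P_z$, $T$ and $h$ refer to $L^*$. Put $\|z\|=\max(1,|x|,|v|)$. Monotonicity, scaling and part 2 give
$$P_z(T>t)\le P_{(1,1)}(T>t\|z\|^{-\alpha})\le C\|z\|^{\alpha\theta}t^{-\theta}. \tag{5.1}$$

Fix the level $x\ge0$. Let $\tau=\min\{n\ge1:I_n>x\}$ and $p(n)=P(\tau>n)>0$. Let $\pi_n$ be the law of
$$Z_n=\Big(\frac{x-I_n}{nb_n},\,-\frac{S_n}{b_n}\Big)$$
given $\tau>n$. We use the stable invariance principle, and the fact that $b_n$ is regularly varying with index $1/\alpha$.

**Step 1: a lower bound.** The events $\{\tau>n\}$, $\{I_n\le-nb_n\}$ and $\{S_n\le-b_n\}$ are decreasing in the increments. By Harris's inequality,
$$\pi_n([1,\infty)^2)\ge c>0\qquad\text{for large }n. \tag{5.2}$$
For every integer $K\ge2$, monotonicity and the invariance principle then give
$$\liminf_n\frac{p(Kn)}{p(n)}\ge cP_{(1,1)}(T>K)\ge c'K^{-\theta}.$$
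Since $\theta<1$, we can fix $K$ with $Kn\,p(Kn)\ge2n\,p(n)$ for all large $n$. Using monotonicity of $p$ and summing over geometric blocks, we get
$$p(\lfloor n/2\rfloor)\le Cp(n),\qquad E[\tau\wedge n]=\sum_{j<n}p(j)\le Cn\,p(n). \tag{5.3}$$

**Step 2: tails.** Take a smooth $\psi:\mathbb R\to[0,1]$ with $\psi(0)=0$ and $\psi=1$ outside $(-1,1)$. The convergence criteria for triangular arrays show that
$$mE[1\wedge(S_1/b_m)^2]\quad\text{and}\quad m\,\big|E[S_1/b_m;|S_1|\le b_m]\big|$$
are bounded in $m$. By Taylor's formula, $|E\psi(s+S_1/b_m)-\psi(s)|\le C/m$ uniformly in $s$.

Stop the walk at $\tau\wedge n$, or earlier if $|S|$ reaches $b_m$. Optional stopping and (5.3) give
$$P\Big(\max_{j\le n}|S_j|\ge b_m,\ \tau>n\Big)\le\frac{C\,E[\tau\wedge n]}m\le C\,\frac nm\,p(n).$$
Fix $\beta\in(\alpha\theta,\alpha)$. Potter's bound $b_m\le C(m/n)^{1/\beta}b_n$ for $m\ge n$ yields
$$\pi_n(\|z\|>r)\le Cr^{-\beta},\qquad r\ge1. \tag{5.4}$$
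So $(\pi_n)$ is tight. Let $\mathcal P$ be its set of limit points as $n\to\infty$. All of them satisfy (5.2) and (5.4).

**Step 3: bounded densities.** Let $\psi\ge0$ now be continuous with compact support in $\mathbb R^2$. Condition at time $\lfloor n/2\rfloor$ and drop the later constraints. With $n'=\lceil n/2\rceil$, (5.3) gives
$$\int\psi\,d\pi_n\le C\sup_{z}E\,\psi\Big(z-\Big(\frac{I_{n'}}{nb_n},\frac{S_{n'}}{b_n}\Big)\Big).$$
The random vector converges in law to $(\int_0^{1/2}L_s^*\,ds,\,L^*_{1/2})$. This limit has a bounded density, because its characteristic function has the integrable modulus $\exp(-c\int_0^{1/2}|s\xi_1+\xi_2|^\alpha\,ds)$. The expectations converge uniformly in $z$, since the translates of $\psi$ are equicontinuous. So all $\pi\in\mathcal P$ have densities bounded by one constant.

**Step 4: conclusion.** For $\pi\in\mathcal P$ and $t>1$ put
$$\Delta_\pi(t)=\int P_z(T>t-1)\,\pi(dz).$$
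Suppose that, along a subsequence, $\pi_n\Rightarrow\pi$ and $m/n\to t$. The Markov property and the invariance principle give
$$p(m)/p(n)\to\Delta_\pi(t). \tag{5.5}$$
Here the boundary event $\{\min_{s\le t-1}X_s=0\}$ is null because $\pi$ has a density.

We claim that
$$t^\theta\Delta_\pi(t)\to\frac1{\Gamma(1-\theta)}\int h\,d\pi\quad\text{as }t\to\infty,\text{ uniformly in }\pi\in\mathcal P. \tag{5.6}$$
On bounded sets, this follows from part 2, the bound (5.1), the density bound and dominated convergence. Outside a large bounded set, (5.1) and (5.4) make the contribution uniformly small. By (5.2), the limit in (5.6) is bounded below uniformly in $\pi$.

Fix $\lambda>0$ and a large $K$, and put $n=\lfloor m/K\rfloor$. By (5.5), every limit point of $p(\lfloor\lambda m\rfloor)/p(m)$ has the form $\Delta_\pi(\lambda K)/\Delta_\pi(K)$ with $\pi\in\mathcal P$. By (5.6), this ratio tends to $\lambda^{-\theta}$ as $K\to\infty$, uniformly in $\pi$. Hence $p(\lfloor\lambda m\rfloor)/p(m)\to\lambda^{-\theta}$. ∎

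## 6. Proof of Theorem 4

We use three classical tests; see [Sa, §§47–48] and [Do]. Call $L$ *regular* if it enters $(0,\infty)$ immediately a.s.

* **Rogozin.** $L$ is regular if and only if $\int_0^1P(L_t>0)\,dt/t=\infty$. Also, $\sup L=\infty$ a.s. if $\int_1^\infty P(L_t>0)\,dt/t=\infty$. Otherwise $L\equiv0$ or $L_t\to-\infty$.
* **Bertoin [Be].** If $L$ has bounded variation and drift $d$, it is regular if and only if $d>0$, or $d=0$ and
$$\int_{(0,1)}\frac{j\,\Pi(dj)}{j+\int_0^j\Pi(-\infty,-s)\,ds}=\infty .$$
* **Erickson [Er].** If $E|L_1|=\infty$, then $\sup L<\infty$ a.s. if and only if
$$\int_{(1,\infty)}\frac{j\,\Pi(dj)}{1+\int_1^j\Pi(-\infty,-s)\,ds}<\infty .$$

Let $a\to\infty$ in (1.5) and use Blumenthal's zero–one law. This gives:

**(a)** If $\int_0^1\theta_t\,dt/t=\infty$, then $Y$ becomes positive immediately a.s. Otherwise $Y\le0$ on an initial interval a.s.

Let $q\downarrow0$ and then $a\downarrow0$ in (1.5), and use (2.1). This gives:

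**(b)** If $\int_1^\infty\theta_t\,dt/t=\infty$, then $M_\infty=\infty$ a.s. Otherwise $M_\infty<\infty$ a.s.

By (2.3), divergence of either integral implies divergence of the corresponding Rogozin integral. The converses need two inequalities.

**First inequality.** Let $L=L^\uparrow-L^\downarrow$ be a difference of independent subordinators. The kernel in (2.4) is at most $1$, and is at least $1/3$ on $[t/3,2t/3]$. Hence
$$\theta_t\ge P(L'_t>0),\qquad\text{where }L'_t=L^\uparrow_{t/3}-3L^\downarrow_t. \tag{6.1}$$

**Second inequality.** This adapts the decomposition at the maximum used by Dembo, Ding and Gao [DDG]. If $E|L_1|<\infty$, $v\ge0$ and $t=n\delta$, then
$$n\,P(M_t\le v)^2\,E(-L_\delta-2v)_+\le4E\sup_{s\le t}|L_s|. \tag{6.2}$$
To prove it, take a grid interval $[s_-,s_+]=[j\delta,(j+1)\delta]$. Let $C_j$ be the event that
$$Y_s\le Y_{s_-}+(L_{s_-}-v)(s-s_-)\quad\text{on }[0,s_-],$$
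$$Y_s\le Y_{s_+}+(L_{s_+}+v)(s-s_+)\quad\text{on }[s_+,t].$$
By independence and time reversal, $P(C_j)\ge P(M_t\le v)^2$, and $C_j$ is independent of $L_{s_+}-L_{s_-}$.

Suppose that $C_j$ holds and $L_{s_+}+v<c<L_{s_-}-v$. Then every maximiser of $Y_s-cs$ on $[0,t]$ lies in $[s_-,s_+]$. For a given $c$ this occurs for at most two values of $j$, and only if $|c|\le\sup_{s\le t}|L_s|$. Integrating over $c$ and taking expectations gives (6.2).

**Small times.** Suppose that $\int_0^1\theta_t\,dt/t<\infty$. Deleting the jumps larger than $1$ in modulus changes neither the regularity of $L$ nor, by (a), this hypothesis. So assume that the jumps are bounded.

By (a), $P(M_t=0)>0$ for some $t$. Apply (6.2) with $v=0$. Since $nEL_{t/n}$ is constant, we get $\sup_nnE|L_{t/n}|<\infty$. Taking dyadic partitions shows that $L$ has bounded variation.

Write $L=L^\uparrow-L^\downarrow$, with at most one of the two subordinators having a drift. By (6.1) and Rogozin's test, $L'$ is not regular. Passing from $L$ to $L'$ preserves the sign of the drift, and changes Bertoin's integral by at most a constant factor. Hence $L$ is not regular.

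**Large times.** Suppose that $\int_1^\infty\theta_t\,dt/t<\infty$, so that $M_\infty<\infty$ a.s. We show that $\sup L<\infty$ a.s.

First let $E|L_1|<\infty$. Since $R_t/t\to EL_1/2$, the mean cannot be positive. If it is negative, or if $L\equiv0$, we are done. In the remaining centred case, choose $v$ with $P(M_\infty\le v)>0$, and then $\delta$ with $P(L_\delta<-2v)>0$. Now (6.2) gives $n\le CE\sup_{s\le n\delta}|L_s|$. The right side is $o(n)$ for a centred integrable Lévy process, which is a contradiction.

Next let $E|L_1|=\infty$. Let $L^\uparrow$ be the sum of the jumps above $1$. Let $L_t^\downarrow$ be $ct$ plus the sum of the moduli of the jumps below $-1$. The part of $L$ with bounded jumps has finite mean. So for large $c>0$ we have $L^\uparrow_t-L^\downarrow_t\le L_t$ eventually, and the running mean of $L^\uparrow-L^\downarrow$ is bounded above.

Apply (b), (6.1) and Rogozin's test to $L^\uparrow-L^\downarrow$. They give $\sup L'<\infty$. The Erickson integrals of $L$ and $L'$ are comparable, so $\sup L<\infty$.

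**Friction.** We have proved that each $\theta_t$-integral diverges together with its Rogozin integral. For any $\gamma\ge0$,
$$x_t=\int_0^te^{-\gamma(t-s)}L_s\,ds,\qquad Y_t=x_t+\gamma\int_0^tx_s\,ds .$$
On an initial interval, $L\le0$ implies $x\le0$, which implies $Y\le0$. With (a), this proves part 1.

If $L\equiv0$ or $L_t\to-\infty$, then $x$ is bounded above. If $x$ is bounded above, then $M_\infty<\infty$. With (b), this proves part 2. ∎
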